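\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\cl}{cl}

\title{Relative Survivable Network Design with Arbitrary Demands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Relative Survivable Network Design asks for a cheapest subgraph that keeps each demand pair connected after a bounded number of edge faults, whenever the input graph does. A $2$-approximation was known when all demands are at most $3$, or when all pairs have the same demand. Otherwise, with largest demand $k$, the known ratios were $2^{O(k^2)}$ for a single demand and $O(k^2\log^2 n\log\log n)$, in time $n^{O(k)}$, for general demands. We give a $2$-approximation for all instances, matching the integrality gap of the natural LP. It runs in polynomial time for every fixed $k$ and on planar graphs, and in quasi-polynomial time without any restriction.

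The result rests on two structure theorems. First, the LP is a product of weakly supermodular cut-covering polytopes, so iterative rounding applies. Second, a minimum $s$--$t$ bond through a given edge can be found by a dynamic program with quasi-polynomially many states. This gives an exact quasi-polynomial algorithm for unweighted undirected Network Diversion, a problem not known to be either polynomial or NP-hard.
\end{abstract}

\section{Introduction}
A standard way to ask for a fault-tolerant network is to prescribe edge connectivity. In Survivable Network Design (SND), each pair $s_i,t_i$ must stay connected after any set of fewer than $k_i$ edge faults. A single small cut in the input can make this impossible. Dinitz, Koranteng and Kortsarz~\cite{DKK22} therefore proposed a \emph{relative} version, in which the subgraph has to survive only those fault sets that the input graph survives. SND has a $2$-approximation, due to Jain~\cite{Jain01}. We show that the relative version has the same guarantee, with no assumption on the demands.

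\subsection{Our Results and Techniques}

\begin{definition}[\cite{DKK22}]
An instance of Relative Survivable Network Design (RSND) consists of an undirected multigraph $G=(V,E)$, weights $w\ge0$ on $E$, and demands $(s_i,t_i,k_i)$. A set $H\subseteq E$ is feasible if, for every $i$ and every $F\subseteq E$ with $|F|<k_i$, the nodes $s_i,t_i$ are connected in $H\setminus F$ whenever they are connected in $G\setminus F$. The objective is to minimize $w(H)$.
\end{definition}

Throughout, $n=|V|$, $m=|E|$ and $k=\max_ik_i$. Running times omit factors polynomial in the input length.

\begin{theorem}\label{thm:main}
RSND has a $2$-approximation with running time $\min\{m^{O(k)},\,m^{O(\log^5m)}\}$. On planar graphs the running time is polynomial for all $k$.
\end{theorem}

The guarantee is relative to the natural LP, whose integrality gap tends to $2$ already for spanning trees. Any smaller constant would improve on Jain's ratio for SND.

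We do not obtain polynomial time when both the graph and $k$ are unrestricted. That question is tied to an older one. In a connected graph, call $S\subset V$ a \emph{bond} if $S$ and its complement both induce connected graphs, and an \emph{$st$-bond} if it also separates $s$ from $t$. \emph{Network Diversion} asks for a minimum-weight $st$-bond whose cut contains a given edge.

\begin{theorem}\label{thm:equiv}
If weighted Network Diversion can be solved in polynomial time, then RSND has a polynomial-time $2$-approximation. If single-demand RSND has a polynomial-time algorithm with any finite ratio, then unweighted Network Diversion can be solved in polynomial time.
\end{theorem}

Whether undirected Network Diversion is polynomial or NP-hard is open~\cite{CWN13,BDFS25}. Our second main result shows that the unweighted problem is not NP-hard, unless all of NP has quasi-polynomial algorithms.

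\begin{theorem}\label{thm:diversion}
Unweighted undirected Network Diversion can be solved exactly in time $m^{O(\log^5m)}$.
\end{theorem}

Parallel edges are allowed, so this covers polynomially bounded positive integer weights.

\paragraph{Difficulties.} The constraints of RSND are indexed by bonds rather than by all cuts. The intersection of two bonds need not be a bond, so the usual uncrossing produces sets that carry no constraint. For the same reason, a minimum cut computation does not find a violated constraint, and even testing feasibility is nontrivial.

\paragraph{Our approaches.} For rounding (Section~\ref{sec:round}), we partition $V$ along the bonds that are too small for their demands. We show that the LP splits into one independent problem per class, with a weakly supermodular requirement. To uncross two sets we move the connected components of their four corners one at a time, and we reroute the paths that join the terminals to the class.

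For separation (Section~\ref{sec:linked}), we search for one path on each side of the optimal bond, since a minimum cut then recovers the bond. We assemble these paths from pieces of an oblivious routing. Where many pieces are needed, that side of the bond is long and narrow. There, polylogarithmically many pieces determine a complete cross-section of it, and they serve as the state of a dynamic program.

\subsection{Related Work}
Dinitz, Koranteng and Kortsarz~\cite{DKK22} gave $2$-approximations for uniform all-pairs demands and for $k\le2$, and a $27/4$-approximation for a single demand of value $3$. Together with Nutov~\cite{DKKN23}, they obtained ratio $2$ for $k\le3$ and ratio $2^{O(k^2)}$ for a single demand. The general bound quoted in the abstract is due to Chekuri and Jain~\cite{CJ23}.

The closest work to Section~\ref{sec:round} is that of Kumar, Nan and Swamy~\cite{KNS25}. They give a $2$-approximation for \emph{cut-relative} SND, which constrains all cuts and is not equivalent to RSND, and they prove that single-demand RSND is APX-hard. We follow their plan of decomposing along small cuts into weakly supermodular problems. Their proof starts from a weakly supermodular function on all cuts, which RSND does not provide.

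Network Diversion was introduced by Curet~\cite{Curet01} and is NP-hard in directed graphs. Weighted undirected planar instances are polynomial~\cite{BDFS25}. The closest work to Section~\ref{sec:linked} is that of Duan~\cite{Duan26}, who uses the trees of R\"acke~\cite{Racke08} to give an $O(\log n)$-approximation for the three-terminal special case, in which only one side has a connectivity condition. We use R\"acke's theorem in an exact algorithm. We also borrow exchanges of path tails as in Pym's linkage theorem~\cite{Pym69}, region growing~\cite{LR99}, sampling in the style of Clarkson~\cite{Clarkson95}, and the binary indexing behind isolating cuts~\cite{LP20}. Our processing of targets in order of cost resembles the method of Suurballe and Tarjan~\cite{ST84}.

\section{RSND with Arbitrary Demands}\label{sec:round}
Proofs omitted from this section are in Appendix~\ref{app:round}.

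\subsection{LP Relaxation}
\subsubsection{Basics}
We may assume that $G$ is connected. We write $\bar S=V\setminus S$, $E[S]$ for the edges inside $S$, and $\delta(S)$ for the edges leaving $S$. Let $d(S)=|\delta(S)|$ and $d_y(S)=\sum_{e\in\delta(S)}y_e$. For disjoint sets, $d(S,T)$ is the number of edges between them. A vertex set is \emph{connected} if it induces a connected graph, and $S$ \emph{splits} $K$ if $K$ meets both $S$ and $\bar S$. We use two elementary facts.
\begin{enumerate}[(B1)]
\item If $P\subseteq S$ and $P'\subseteq\bar S$ are connected, then some bond $S'$ with $\delta(S')\subseteq\delta(S)$ separates $P$ from $P'$. (Delete the component of $G[S]$ containing $P$, and take the component of the remainder containing $P'$.)
\item If $A$ is a bond and $\emptyset\ne\delta(S)\subseteq\delta(A)$, then $S\in\{A,\bar A\}$.
\end{enumerate}
Our relaxation is
\begin{equation}\tag{LP}\label{lp}
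\min\Big\{\sum_ew(e)x_e\ :\ x\in[0,1]^E,\quad d_x(S)\ge\min(k_i,d(S))\ \text{ for all $i$ and all $s_it_i$-bonds $S$}\Big\}.
\end{equation}
The following characterization appears in~\cite{DKKN23}.

\begin{lemma}\label{lem:valid}
A set $H\subseteq E$ is feasible if and only if its indicator vector is feasible for \eqref{lp}.
\end{lemma}

\subsubsection{Linked Sets and Weak Supermodularity}
We relax the notion of a bond by keeping only the connectivity that matters to a given part of the graph.

\begin{definition}
Let $K\subseteq V$. A set $S$ is \emph{$K$-linked} for $(s,t)$ if it separates $s$ from $t$, and each of $s,t$ has a path to $K$ that uses no edge of $\delta(S)$.
\end{definition}

Every $st$-bond that splits $K$ is $K$-linked. Conversely, by (B1), the cut of a $K$-linked set contains the cut of an $st$-bond that splits $K$.

Add a demand $(u,v,0)$ for every pair of distinct nodes, which changes nothing in the instance. For edge weights $y\ge0$ and $\emptyset\ne X\subsetneq K$, define
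\[
g_{K,y}(X)=\max\{k_i-d_y(S)\ :\ S\cap K=X,\ S\text{ is $K$-linked for }(s_i,t_i)\},
\]
where the maximum is over $i$ and $S$. The added demands make this finite. Put $g_{K,y}(\emptyset)=g_{K,y}(K)=0$. The function is symmetric under $X\mapsto K\setminus X$.

\begin{theorem}[Weak Supermodularity]\label{thm:ws}
Let $K\subseteq V$, $y\ge0$ and $g=g_{K,y}$. For all $X,Y\subseteq K$,
\[
g(X)+g(Y)\le\max\{g(X\cap Y)+g(X\cup Y),\ g(X\setminus Y)+g(Y\setminus X)\}.
\]
\end{theorem}

\subsection{Decomposition}
Call $S$ a \emph{small bond} if, for some $i$, it is an $s_it_i$-bond with $d(S)<k_i$. Two nodes are in the same \emph{class} if no small bond separates them. An edge between different classes is \emph{forced}. For a class $K$, let $f_K=g_{K,y}$, where $y$ is $0$ on $E[K]$ and $1$ elsewhere. This function is integer-valued, and it is weakly supermodular by Theorem~\ref{thm:ws}.

A bond may split many classes. The next lemma, which comes from applying Theorem~\ref{thm:ws} to the union of two classes, implies that the constraints of such bonds are redundant.

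\begin{lemma}\label{lem:tight}
Let $x$ be feasible for \eqref{lp}. An $s_it_i$-bond $A$ with $d_x(A)=k_i\ge1$ splits at most one class.
\end{lemma}

\begin{theorem}[Structure Theorem]\label{thm:structure}
A vector $x\in[0,1]^E$ is feasible for \eqref{lp} if and only if $x_e=1$ on all forced edges and
\begin{equation}\label{eq:class}
x(\delta(X)\cap E[K])\ge f_K(X)\qquad\text{for every class $K$ and every }X\subseteq K.
\end{equation}
\end{theorem}
\begin{proof}
Let $x^K$ equal $x$ on $E[K]$ and $1$ elsewhere. Condition~\eqref{eq:class} says that $d_{x^K}(S)\ge k_i$ whenever $S$ is $K$-linked for $(s_i,t_i)$.

Suppose $x$ is feasible. A forced edge crosses a small bond, so it has value $1$. The cut of a $K$-linked set $S$ contains that of an $s_it_i$-bond $S'$ splitting $K$. Since $S'$ is not small, $d_{x^K}(S)\ge d_x(S')\ge k_i$.

Conversely, suppose $x$ satisfies both conditions but is infeasible. The all-ones vector is feasible. Let $x'$ be the last feasible point on the segment from it to $x$. Some constraint violated by $x$, say that of the $s_it_i$-bond $A$, is tight at $x'$. As $d_x(A)<d(A)$, some edge of $\delta(A)$ is not forced, so $A$ splits a class $K$ and is not small. Hence $d_x(A)<k_i=d_{x'}(A)$. By Lemma~\ref{lem:tight}, $A$ splits no other class. So $d_x(A)=d_{x^K}(A)\ge k_i$, a contradiction.
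\end{proof}

\subsection{Algorithm and Analysis}
We use Jain's theorem in the following form.

\begin{theorem}[\cite{Jain01}]\label{thm:jain}
Let $(K,E')$ be a graph. Let $f:2^K\to\mathbb Z$ be symmetric, weakly supermodular and positive somewhere, with $f(\emptyset)=0$. Every extreme point of $\{x\in[0,1]^{E'}:x(\delta_{E'}(X))\ge f(X)\ \forall X\}$ has a coordinate of value at least $1/2$.
\end{theorem}

\begin{lemma}\label{lem:round}
Given a separation oracle for \eqref{lp}, we can find in polynomial time a feasible solution of weight at most twice the LP optimum.
\end{lemma}
\begin{proof}
Let LP$(F)$ be \eqref{lp} with the edges of $F$ fixed to $1$ and dropped from the objective. Start with $F=\emptyset$. While $F$ is infeasible, find an optimal extreme point $x$ of LP$(F)$ by the ellipsoid method~\cite{GLS88}, and add to $F$ an edge $e\notin F$ with $x_e\ge1/2$. This lowers the LP value by at least $w(e)/2$, which gives the ratio.

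It remains to show that $e$ exists. This is clear if $F$ misses a forced edge. Otherwise, by Theorem~\ref{thm:structure}, the feasible region is a product over the classes, so $x$ is extreme in each factor. The factor of $K$ has requirement $f_K(X)-|\delta(X)\cap E[K]\cap F|$. Subtracting a cut function preserves weak supermodularity, and some requirement is positive because $F$ is infeasible. Now apply Theorem~\ref{thm:jain}.
\end{proof}

Separation reduces to the following problem. In \emph{Linked Cut} we are given $G$, nodes $s\neq t$, a set $K$, and rational weights $y\in[0,1]^E$ with $y_e=1$ outside $E[K]$. We must find a $K$-linked set minimizing $d_y$, or report that none exists. By (B1), the answer may be taken to be a bond.

\begin{theorem}\label{thm:linked}
Linked Cut can be solved in time $m^{O(\log^5m)}$.
\end{theorem}

We prove this in Section~\ref{sec:linked}. Taking $y=1$ and letting $K$ be the two ends of the given edge yields Theorem~\ref{thm:diversion}.

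\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
A vector $x\in[0,1]^E$ violates the constraint of an $s_it_i$-bond $S$ exactly when $d_x(S)<k_i$ and some $e\in\delta(S)$ has $x_e<1$. So we can separate by solving Network Diversion in $G$, with weights $x$, for each demand and each such edge. Lemma~\ref{lem:round} gives the first claim.

For the second, give an edge $b$ weight $1$ and all other edges weight $0$, and take the single demand $(s,t,k)$. By Lemma~\ref{lem:valid}, the optimum is positive exactly when $b$ crosses an $st$-bond with at most $k$ edges. Any finite ratio decides this. Self-reduction by contracting edges finds the bond.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:round} it suffices to separate. For planar $G$, combine the oracle just described with the polynomial algorithm for weighted planar Network Diversion~\cite{BDFS25}.

In general, $u$ and $v$ are in different classes exactly when, for some $i$, Linked Cut for $(s_i,t_i)$ with $K=\{u,v\}$ and $y=1$ has value below $k_i$. Given the classes and $x$, we check the forced edges and then solve Linked Cut with weights $x^K$ for each class and each demand. A value below $k_i$ gives a violated bond. If there is none, $x$ is feasible by Theorem~\ref{thm:structure}. Theorem~\ref{thm:linked} now gives the quasi-polynomial bound.

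Only values below $k$ matter here, and these can also be found in time $m^{O(k)}$. Guess the fewer than $k$ edges of the optimal cut that lie outside $E[K]$. Take any paths from $s$ and from $t$ that avoid these edges and stop on first reaching $K$. They do not cross the optimal cut, so a minimum cut between them is optimal.
\end{proof}

\section{Linked Cut in Quasi-Polynomial Time}\label{sec:linked}
This section proves Theorem~\ref{thm:linked}. Omitted proofs are in Appendix~\ref{app:linked}.

To break ties, number the edges $e_1,\dots,e_m$ and let $\hat y_{e_j}=y_{e_j}+2^{j-m-1}/\Delta$, where $\Delta$ is a common denominator of $y$. Write $\hat d=d_{\hat y}$. Distinct cuts have distinct $\hat d$-values, and a minimizer of $\hat d$ over any family also minimizes $d_y$. Assume that a $K$-linked set exists, and let $A\ni s$ be the one minimizing $\hat d$. It is a bond by (B1).

\subsection{Pieces and Cross-Sections}

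\begin{theorem}[Oblivious routing~\cite{Racke08}]\label{thm:racke}
There is an integer $\alpha=O(\log n)$ for which the following can be computed in polynomial time. Each pair of nodes gets a distribution on polynomially many paths between them. Whenever a multiset of pairs can be joined by edge-disjoint paths, routing each pair by its distribution puts expected load at most $\alpha$ on every edge.
\end{theorem}

A \emph{piece} is a subpath of one of these paths, a single edge, or a single node. There are $m^{O(1)}$ pieces. We identify paths and walks with their vertex sets when convenient. The next lemma says that a set is narrow wherever no piece inside it makes much progress.

\begin{lemma}\label{lem:thin}
Let $B\subseteq V$, and suppose $\pi:B\to\mathbb R$ varies by at most $h>0$ on every piece contained in $B$. For every $c$ there is a set $T$ with $\{\pi\le c\}\subseteq T\subseteq\{\pi\le c+h\}$ such that $d(T,B\setminus T)$ is at most $\alpha$ times the number of edges of $\delta(B)$ whose end in $B$ has $\pi$-value in $(c-2h,c+h]$.
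\end{lemma}

Fix $W\subseteq V\setminus K$, so that all edges touching $W$ have $y$-weight $1$. For $Z\subseteq W$, let $\cl(Z)$ be the unique minimizer of $\hat d(Y)$ over $Z\subseteq Y\subseteq W$. It also minimizes $d$. By submodularity, $\cl$ is monotone and
\begin{equation}\label{eq:hold}
\hat d(S\cup\cl(Z))\le\hat d(S)\qquad\text{whenever }Z\subseteq S\subseteq V.
\end{equation}

\begin{lemma}[Cross-Section Lemma]\label{lem:cross}
Let $W_0,W_1$ be disjoint subsets of a nonempty set $W\subseteq V\setminus K$. Suppose every connected $D\subseteq W$ meeting both $W_0$ and $W_1$ has $d(D)\ge d(W)/2$. Then there is a union $Z\subseteq W$ of $O(\log^5m)$ pieces such that $\cl(Z)$ meets every $W_0$--$W_1$ path in $G[W]$.
\end{lemma}

\subsection{Decomposition}
We describe the side $A$, rooted at $s$. Everything applies equally to $\bar A$, rooted at $t$, for which we use primes.

Let $P_*$ be a walk in $G[A]$ from $s$ to $K$ made of as few pieces as possible. Let $M$ be their number, and let $s=p_0,p_1,\dots,p_M\in K$ be their endpoints.

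\begin{lemma}\label{lem:window}
There are an integer $\Lambda=O(\log^2m)$, depending only on $m$ and $\alpha$, and partitions $A=L_i\cup R_i$ for $0\le i\le M-2$, with $L_0\subseteq L_1\subseteq\cdots$, such that the following hold.
\begin{enumerate}
\item $L_i$ is connected, avoids $K$, and contains $P_*$ up to $p_i$. Every component of $G[R_i]$ meets $K$, and $R_i$ contains $P_*$ from $p_{i+2}$ on.
\item If $0\le a\le M-\Lambda$, then there are $a\le i<j\le a+\Lambda-2$ such that $W=L_j\setminus L_i$ satisfies $d(W,\bar A)\ge3\,d(W,A\setminus W)$, no edge joins $L_i$ to $R_j$, and no node of $W$ is adjacent to both.
\end{enumerate}
\end{lemma}

We call such a pair $(i,j)$ a \emph{window}. The algorithm does not know the windows, but cheaper bonds locate them. Let $\mu(v,v')$ be the least number of edges in the cut of an $st$-bond separating $v$ from $v'$, or $\infty$ if there is none. Fix any $u\in K$, and for integers $\theta\ge0$ let
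\[
U_\theta=\{s,t\}\cup\{v:\mu(v,u)\le\theta\}.
\]

\begin{lemma}\label{lem:locate}
If $(i,j)$ is a window and $\theta=d(L_i)$, then $\theta<d_y(A)$, $L_i\subseteq U_\theta$, and $R_j\cap U_\theta=\emptyset$.
\end{lemma}

Let $a(\theta)$ be the largest $a\le M$ such that $P_*$ up to $p_a$ lies in $U_\theta$. It is nondecreasing, and $a(0)=0$.

\begin{lemma}[Structure Lemma]\label{lem:state}
There is an $N=O(\log^5m)$ such that the following hold for all $\theta\ge0$. First, $a(\theta+1)\le a(\theta)+\Lambda$, and if $d_y(A)\le\theta+1$ then $M\le a(\theta)+\Lambda$. Second, there are a partition $A=L\cup X\cup R$ and a union $Z\subseteq A$ of at most $N$ pieces such that:
\begin{enumerate}
\item no edge joins $L$ to $R$;
\item $U_\theta\cap A\subseteq L$;
\item $P_*$ from $p_{a(\theta)}$ on lies in $Z\cup R$;
\item $\hat d(S\cup X)\le\hat d(S)$ for every $S\supseteq Z$.
\end{enumerate}
\end{lemma}
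\begin{proof}
Let $a=a(\theta)$. The first statement is clear if $M\le a+\Lambda$. Otherwise take a window $(i,j)$ with $a+1\le i<j\le a+\Lambda-1$. Since $L_i$ contains $P_*$ up to $p_{a+1}$, it is not contained in $U_\theta$. Lemma~\ref{lem:locate} gives $\theta+1\le d(L_i)<d_y(A)$ and $R_j\cap U_{\theta+1}=\emptyset$. As $p_{j+2}\in R_j$, we get $a(\theta+1)\le a+\Lambda$.

For the second statement, if $M\le a+2\Lambda$, take $L=A$ and let $Z$ be $P_*$ from $p_a$ on. Otherwise take $(i,j)$ as above and a later window $(i_1,j_1)$ with $a+\Lambda+1\le i_1<j_1\le a+2\Lambda-1$. Let $W=L_{j_1}\setminus L_{i_1}$, and let $W_0$ and $W_1$ be its nodes adjacent to $L_{i_1}$ and to $R_{j_1}$, respectively.

If a connected $D\subseteq W$ meets both, then $L_{i_1}\cup D\cup R_{j_1}$ is $K$-linked. Its weight is at most $d_y(A)-d(W,\bar A)+d(W,A\setminus W)+d(D)$. The optimality of $A$ therefore gives
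\[
d(D)\ge d(W,\bar A)-d(W,A\setminus W)\ge d(W)/2 .
\]
By Lemma~\ref{lem:cross} there is a union $Z_0$ of $O(\log^5m)$ pieces such that $X=\cl(Z_0)$ separates $L_{i_1}$ from $R_{j_1}$ in $G[A]$. Let $R$ be the set of nodes reachable from $R_{j_1}$ in $G[A\setminus X]$, and let $L=A\setminus(X\cup R)$. This gives property~1. We have $X\cup R\subseteq R_{i_1}\subseteq R_j$, which gives property~2. Let $Z$ consist of $Z_0$ and the part of $P_*$ from $p_a$ to $p_{j_1+2}$. Then property~3 follows from Lemma~\ref{lem:window}, and property~4 from~\eqref{eq:hold}.
\end{proof}

\subsection{Algorithm and Analysis}
Suppose for now that $U_0,\dots,U_\Theta$ are known. We maintain lists $\mathcal L_\theta$ of pairs $(P,P')$, where $P$ is a walk from $s$ and $P'$ is a walk from $t$. An \emph{extension} of a pair appends at most $\Lambda$ pieces to each walk. A \emph{state} is a tuple $(v,v',Z,Z')$ of two nodes and two unions of at most $N$ pieces each.
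\begin{enumerate}
\item Let $\mathcal L_0$ contain the pair of trivial walks.
\item For $\theta=1,\dots,\Theta$ and each state $(v,v',Z,Z')$, consider the extensions $(P,P')$ of pairs in $\mathcal L_{\theta-1}$ that lie in $U_\theta$, end at $v$ and $v'$, and have $P\cup Z$ disjoint from $P'\cup Z'$. If there are any, put into $\mathcal L_\theta$ one for which the minimum $\hat d$-cut between $P\cup Z$ and $P'\cup Z'$ is smallest.
\item For each extension of a pair in $\mathcal L_\Theta$ whose walks are disjoint and end in $K$, compute the minimum $\hat d$-cut between the walks. Return the best of these cuts, if there is one.
\end{enumerate}
There are $m^{O(N)}$ states, and each pair has $m^{O(\Lambda)}$ extensions. So the running time is $m^{O(\log^5m)}$ for $\Theta\le m$. Any set returned is $K$-linked.

\begin{lemma}\label{lem:dp}
If $d_y(A)\le\Theta+1$, then the algorithm returns $A$.
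\end{lemma}
\begin{proof}
Call a pair \emph{$\theta$-good} if $P\subseteq A\cap U_\theta$ ends at $p_{a(\theta)}$ and $P'\subseteq\bar A\cap U_\theta$ ends at $p'_{a'(\theta)}$. We show by induction that $\mathcal L_\theta$ contains a $\theta$-good pair. This suffices: by Lemma~\ref{lem:state}, a $\Theta$-good pair extends to two walks that reach $K$ inside $A$ and $\bar A$, and the minimum cut between them is $A$.

The case $\theta=0$ is clear. By Lemma~\ref{lem:state}, a $(\theta-1)$-good pair has a $\theta$-good extension $(P,P')$. Take $L,X,R,Z$ and $L',X',R',Z'$ from that lemma. Then $(P,P')$ is a candidate for the state $(p_{a(\theta)},p'_{a'(\theta)},Z,Z')$. Let $(Q,Q')$ be the pair kept for this state, and let $B\supseteq Q\cup Z$ be its minimum cut. We claim that $(Q,Q')$ is $\theta$-good.

Let $\Omega=L\cup L'$. By property~2, it contains $U_\theta$ and hence all four walks. So $X$ avoids $Q'\cup Z'$, and property~4 together with the uniqueness of minimum cuts gives $X\subseteq B$. Likewise $X'\subseteq\bar B$. Now exchange $A$ and $B$ on $\Omega$:
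\[
A_1=(B\cap\Omega)\cup(A\setminus\Omega),\qquad B_1=(A\cap\Omega)\cup(B\setminus\Omega).
\]
We check edge by edge that
\begin{equation}\label{eq:splice}
\hat d(A_1)+\hat d(B_1)\le\hat d(A)+\hat d(B).
\end{equation}
An edge contributes equally to both sides unless it has exactly one end in $\Omega$ and the sets $A,B$ disagree at both of its ends. In that case its end outside $\Omega$ lies in $R\cup R'$. By property~1 the edge is in $\delta(A)$, and therefore also in $\delta(B)$. So it is counted twice on the right, which proves~\eqref{eq:splice}.

The set $B_1$ separates $P\cup Z$ from $P'\cup Z'$, so $\hat d(B_1)\ge\hat d(B)$ by the choice of $(Q,Q')$. Hence $\hat d(A_1)\le\hat d(A)$. Moreover, $A_1$ contains $Q\cup Z\cup R$ and avoids $Q'\cup Z'\cup R'$, so it is $K$-linked by property~3. Thus $A_1=A$, which gives $Q\subseteq A$ and $Q'\subseteq\bar A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linked}]
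We first compute $\mu$. Note that $\mu(v,v')$ is the value of Linked Cut with $K=\{v,v'\}$ and $y=1$, and that it is at least $1$. Suppose all values of $\mu$ up to $\Theta$ are known. Then $U_0,\dots,U_\Theta$ are known for each of these instances, and by Lemma~\ref{lem:dp} the algorithm identifies the pairs with $\mu=\Theta+1$. After $m$ such rounds, $\mu$ is known. One more run, with $\Theta=m$, solves the given instance.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BDFS25} M. Bentert, P. G. Drange, F. V. Fomin, S. Simonnes. Planar network diversion. SEA 2025. arXiv:2502.16714.
\bibitem{CJ23} C. Chekuri, R. Jain. Approximation algorithms for network design in non-uniform fault models. ICALP 2023. arXiv:2403.15547.
\bibitem{Clarkson95} K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. J. ACM 42, 1995.
\bibitem{CWN13} C. A. Cullenbine, R. K. Wood, A. M. Newman. Theoretical and computational advances for network diversion. Networks 62, 2013.
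\bibitem{Curet01} N. D. Curet. The network diversion problem. Military Operations Research 6, 2001.
\bibitem{DKK22} M. Dinitz, A. Koranteng, G. Kortsarz. Relative survivable network design. APPROX 2022. arXiv:2206.12245.
\bibitem{DKKN23} M. Dinitz, A. Koranteng, G. Kortsarz, Z. Nutov. Improved approximations for relative survivable network design. WAOA 2023. arXiv:2304.06656.
\bibitem{Duan26} Q. Duan. An $O(\log n)$-approximation for three-terminal reachability-preserving minimum edge cut. arXiv:2607.20114, 2026.
\bibitem{GLS88} M. Gr\"otschel, L. Lov\'asz, A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{Jain01} K. Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. Combinatorica 21, 2001.
\bibitem{KNS25} N. Kumar, J. J. Nan, C. Swamy. Tight guarantees for cut-relative survivable network design via a decomposition technique. ESA 2025. arXiv:2507.04473.
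\bibitem{LR99} T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. J. ACM 46, 1999.
\bibitem{LP20} J. Li, D. Panigrahi. Deterministic min-cut in poly-logarithmic max-flows. FOCS 2020.
\bibitem{Pym69} J. S. Pym. The linking of sets in graphs. J. London Math. Soc. 44, 1969.
\bibitem{Racke08} H. R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
\bibitem{ST84} J. W. Suurballe, R. E. Tarjan. A quick method for finding shortest pairs of disjoint paths. Networks 14, 1984.
\end{thebibliography}

\appendix
\section{Proofs from Section~\ref{sec:round}}\label{app:round}

\begin{proof}[Proof of Lemma~\ref{lem:valid}]
If $H$ violates the constraint of an $s_it_i$-bond $S$, then $F=H\cap\delta(S)$ has fewer than $k_i$ edges and disconnects the pair in $H$ but not in $G$. Conversely, let $F$ be such a fault set. Apply (B1) to the component of $s_i$ in $H\setminus F$ to get an $s_it_i$-bond $S$ with $H\cap\delta(S)\subseteq F$. An $s_i$--$t_i$ path in $G\setminus F$ crosses $\delta(S)$ at an edge outside $H$. Hence $|H\cap\delta(S)|<\min(k_i,d(S))$.
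\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ws}]
If one of $X\cap Y$, $X\setminus Y$, $Y\setminus X$ and $K\setminus(X\cup Y)$ is empty, then by symmetry of $g$ one of the two sums equals $g(X)+g(Y)$. So assume all four are nonempty. Let $A$ and $B$ attain $g(X)$ and $g(Y)$, for demands of values $k_A$ and $k_B$.

\emph{Recoloring.} Color $V$ by $\mathbb Z_4$ so that $A$ consists of colors $0,1$ and $B$ of colors $1,2$. Let $K_j$ be the set of nodes of $K$ with color $j$. We must show that
\begin{equation}\label{eq:goal}
g(X)+g(Y)\le\max\{g(K_0)+g(K_2),\ g(K_1)+g(K_3)\}.
\end{equation}
A \emph{region} is a component of a color class, except that the components of color $j$ meeting $K$ are merged into one \emph{special} region. Let $\Gamma$ be the graph on regions in which two regions are adjacent if their colors have different parity and $G$ has an edge between them.

An edge $e$ contributes to $d_y(A)+d_y(B)$ its weight $y_e$ times the distance between the colors of its ends on the $4$-cycle. Suppose we give each region a new color of the same parity, and define $A',B'$ from the new colors. Edges within a region keep distance $0$, edges between different parities keep distance $1$, and all other edges had distance $2$. So
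\begin{equation}\label{eq:recolor}
d_y(A')+d_y(B')\le d_y(A)+d_y(B).
\end{equation}

\emph{Arms.} For $j=0,1,2,3$, the colors $j$ and $j+1$ form the sets $A,B,\bar A,\bar B$, respectively. Each contains one terminal $\sigma_j$ of its demand and a path from $\sigma_j$ to $K$. An \emph{arm system} consists of paths $P_0,\dots,P_3$ in $\Gamma$ such that:
\begin{itemize}
\item $P_j$ starts at the region of $\sigma_j$, and its last region, its \emph{end}, is its only special region;
\item $P_j\cap P_{j+2}=\emptyset$, and every region in $P_j\cap P_{j+1}$ has the parity of $j+1$.
\end{itemize}
The four paths above project to an arm system. In any arm system, a region lies on at most two arms. Give each region on $P_j$ the color in $\{j,j+1\}$ that has its parity. The second condition makes this consistent. Each arm lifts to a path in $G$ from its terminal to $K$, so $A'$ and $B'$ are $K$-linked for their demands however the other regions are colored.

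\emph{Case 1: in some arm system, no end receives color $j$.} Color the remaining regions without using $j$, so that no node of $K$ has color $j$. The sets with colors $\{j,j+1\}$ and $\{j-1,j\}$ are a side of $A'$ and a side of $B'$, in some order, so both meet $K$. Exactly two special regions have the parity of $j+1$. Hence these two sets meet $K$ in $K_{j-1}$ and $K_{j+1}$, in some order, and \eqref{eq:recolor} gives~\eqref{eq:goal}.

\emph{Case 2: in every arm system, the ends receive all four colors.} Then the ends are distinct. Either the end of each $P_j$ receives color $j$, or the end of each $P_j$ receives color $j+1$. So the parities of the ends alternate with $j$. Take an arm system of least total length. We claim that its arms are pairwise disjoint.

Suppose not. For each arm $P_j$ that meets another, let $z_j$ be its last shared region, and let $P_{\tau(j)}$ be the other arm through $z_j$, so $\tau(j)=j\pm1$. The \emph{tail} of $P_j$, its part after $z_j$, contains its end and meets no other arm. The map $\tau$ has a cycle $J$, of length $2$ or $4$. For all $j\in J$ simultaneously, replace $P_{\tau(j)}$ by its initial segment up to $z_j$ followed by the tail of $P_j$. Since $z_j$ comes no later than $z_{\tau(j)}$ on $P_{\tau(j)}$, each tail is used exactly once, and the result is an arm system.

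If $|J|=2$, two consecutive arms have exchanged ends, so the parities no longer alternate. If $|J|=4$, then $z_j\ne z_{\tau(j)}$ because no region lies on three arms, so the total length has decreased. Both are contradictions, and the claim follows.

Let $S_j$ be the union of the regions on $P_j$. It avoids $P_{j+2}$, so it is $K$-linked for the demand of $\sigma_j$. The four sets $S_j$ are disjoint, and they meet $K$ in $K_0,\dots,K_3$ in some order. An edge lies in at most two of their cuts, and only if it lies in $\delta(A)\cup\delta(B)$. Therefore
\[
\sum_jg(K_j)\ge2k_A+2k_B-2d_y(A)-2d_y(B)=2g(X)+2g(Y),
\]
which implies~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tight}]
Suppose $A$ splits two classes $K_1,K_2$, and let $K=K_1\cup K_2$. For $\tau\ge0$, obtain $y$ from $x$ by adding $\tau$ to every edge outside $\delta(A)$. Consider the inequalities $d_y(S)\ge k_j$, over all $j$ and all $s_jt_j$-bonds $S$ that split $K$.

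At $\tau=0$ one of them fails, because a small bond separates $K_1$ from $K_2$. Every bond that fails is small, so it splits no class and, by (B2), its cut has an edge outside $\delta(A)$. Hence there is a least $\tau>0$ at which all the inequalities hold, and at this $\tau$ a small bond is tight. Fix this $y$ and let $g=g_{K,y}$. Then $g\le0$ everywhere and $g(K_1)=g(A\cap K)=0$.

By Theorem~\ref{thm:ws}, $g$ vanishes on $K_1\cap A$ or on $K_1\setminus A$. So some $S$ that splits $K_1$ but not $K_2$ is $K$-linked for a demand $j$ and has $d_y(S)=k_j$. Let $S'$ be an $s_jt_j$-bond splitting $K$ with $\delta(S')\subseteq\delta(S)$. The cut $\delta(S\triangle S')=\delta(S)\setminus\delta(S')$ has $y$-weight zero. Since $\tau>0$ and $d_y(A)\ge1$, it is a proper subset of $\delta(A)$, so it is empty by (B2).

Thus $S$ is itself a bond. It splits $K_1$, so it is not small, and $d_x(S)\ge k_j=d_y(S)$. This forces $\delta(S)\subseteq\delta(A)$, so $S\in\{A,\bar A\}$. But $A$ splits $K_2$ and $S$ does not.
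\end{proof}

\section{Proofs from Section~\ref{sec:linked}}\label{app:linked}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
By Menger's theorem, there is a set $T$ of the required form such that $G[B]$ has $d(T,B\setminus T)$ edge-disjoint paths from $\{\pi\le c\}$ to $\{\pi>c+h\}$. Trim each path to start at its last node with $\pi\le c$. Since edges are pieces, that node has $\pi>c-h$.

Route the endpoint pairs of these paths by Theorem~\ref{thm:racke}. No routed path stays in $B$, since $\pi$ differs by more than $h$ at its ends. Its maximal initial segment in $B$ is a piece, so it leaves $B$ from a node with $\pi$-value in $(c-2h,c+h]$. Each edge carries load at most $\alpha$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
Define the \emph{level} of $v\in A$ to be the least number of pieces in an $s$--$v$ walk in $G[A]$. Levels vary by at most $1$ on any piece in $A$, the node $p_i$ has level $i$, and the nodes of $K\cap A$ have level at least $M$. For an interval $I$, let $\ell(I)$ count the edges of $\delta(A)$ whose end in $A$ has level in $I$.

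For $0\le i\le M-2$, apply Lemma~\ref{lem:thin} to $A$ with $h=1$ and $c=i$, and let $T_i$ be the component of $s$ in the resulting set. Then $T_i$ contains all nodes of level at most $i$ and no node of level above $i+1$, and
\[
1\le\gamma_i:=d(T_i,A\setminus T_i)\le\alpha\,\ell([i-1,i+1]).
\]
Let $R_i$ be the union of the components of $G[A\setminus T_i]$ that meet $K$. Let $D_i$ be the union of the other components, and let $L_i=T_i\cup D_i$. The sets $T_i$ are nested, so the sets $L_i$ are too. From $p_{i+2}$ on, $P_*$ stays at levels at least $i+2$. Part~1 follows.

Every edge between $L_i$ and $R_i$ leaves $T_i$, so both its ends have level in $[i,i+2]$. Also, $A\setminus D_i$ is $K$-linked and $D_i$ avoids $K$, so the optimality of $A$ gives $d(D_i,\bar A)\le d(D_i,T_i)\le\gamma_i$.

For part~2, let $J=O(\alpha\log m)$ be the least integer with $(1+\frac1{4\alpha})^J>m$, and let $\Lambda=6J+6$. Put $c=a+3J+2$ and $I_r=[c-3r,c+3r]$. Since $\ell(I_1)\ge1$, some $r\in\{1,\dots,J\}$ has $\ell(I_{r+1})\le(1+\frac1{4\alpha})\ell(I_r)$. Take $i=c-3r-2$ and $j=c+3r+2$. Then
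\[
d(W,A\setminus W)\le\gamma_i+\gamma_j\le\alpha\big(\ell(I_{r+1})-\ell(I_r)\big)\le\tfrac14\ell(I_r).
\]
Every node with level in $I_r$ lies in $W\cup D_i$, so $d(W,\bar A)\ge\ell(I_r)-\gamma_i\ge\frac34\ell(I_r)$. The two adjacency conditions hold because $j>i+2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:locate}]
Let $W=L_j\setminus L_i$. Since $A$ is connected, $d(W,A\setminus W)>0$, and so
\begin{equation}\label{eq:cheap}
\theta+d_y(R_j)=d_y(A)-d(W,\bar A)+d(W,A\setminus W)<d_y(A).
\end{equation}
In particular $\theta<d_y(A)$. As $y\le1$, no $st$-bond with at most $\theta$ edges splits $K$. By (B1), one such bond separates $L_i$ from $\bar A$. Since $\bar A$ meets $K$, this bond separates $L_i$ from $u$. Hence $L_i\subseteq U_\theta$.

Now suppose that an $st$-bond $C$ with $d(C)\le\theta$ contains $K$ but misses some $v\in R_j$. Contract each component of $G\setminus(\delta(C)\cup\delta(R_j))$. We claim that no single component $Y$ meets all paths from $\{s,t\}$ to $K$. One terminal reaches $K$ inside $C$, and $t$ reaches $K$ inside $\bar A$, so such a $Y$ would lie in $C\setminus R_j$. But the terminal in $\bar C$ reaches $v$ inside $\bar C$, and $v$ reaches $K$ inside $R_j$. This proves the claim.

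By Menger's theorem, the contracted graph has vertex-disjoint paths from $s$ and from $t$ to components meeting $K$. The union of the components on one of these paths is $K$-linked, and it has weight at most $\theta+d_y(R_j)$. This contradicts~\eqref{eq:cheap}.
\end{proof}

\section{Proof of Lemma~\ref{lem:cross} (Cross-Section Lemma)}

\paragraph{A coordinate on $W$.} Let $\rho=d(W)/2$. Put $\pi=0$ on $W_0$. For any other $v\in W$, let $\pi(v)$ be the minimum of $\rho$ and all values $d(D)$, where $D\subseteq W$ is connected, contains $v$ and meets $W_0$. Then $\pi$ is half-integral and $\pi=\rho$ on $W_1$. Moreover,
\begin{equation}\label{eq:lip}
\text{if $P\subseteq D\subseteq W$ and $P$ is connected, then $\pi$ varies by at most $d(D)$ on $P$.}
\end{equation}
To see this, replace $D$ by its component containing $P$, which does not increase $d(D)$, and use the subadditivity of $d$.

Let $\nu(I)$ count the edges of $\delta(W)$ whose end in $W$ has $\pi$-value in $I$. There is a $c\in[\rho/4,3\rho/4]$ with
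\begin{equation}\label{eq:max}
\nu([c-r,c+r])\le16r\qquad\text{for all }r>0.
\end{equation}
This is the Hardy--Littlewood covering argument. If there were no such $c$, then $[\rho/4,3\rho/4]$ would be covered by open intervals $I$ with $\nu(I)>8|I|$. A minimal finite subcover covers no point more than twice, which gives $\rho/2\le\sum|I|<2\cdot2\rho/8$, a contradiction.

\paragraph{The invariant.} For $r=\rho,\rho/2,\rho/4,\dots$ we maintain $Z$, its closure $X=\cl(Z)$, and a set $B\subseteq W\setminus X$ such that:
\begin{enumerate}[(i)]
\item $|\pi-c|\le2r$ on $B$;
\item $d(B,W\setminus(X\cup B))\le r$;
\item if $vv'$ is an edge of $G[W\setminus X]$ and the interval between $\pi(v)$ and $\pi(v')$ meets $[c-r,c+r]$, then $v,v'\in B$.
\end{enumerate}
Initially $Z=X=\emptyset$ and $B=W$. After $O(\log m)$ steps we have $r<1/8$, and then $\pi$ is constant on $B$ by (i). A $W_0$--$W_1$ path avoiding $X$ would have an edge with $\pi(v)\le c<\pi(v')$, contradicting (iii). So it suffices to halve $r$ while adding $O(\log^4m)$ pieces to $Z$.

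By (i), (ii) and~\eqref{eq:max}, at most $33r$ edges go from $B$ to $V\setminus(X\cup B)$. Since $d(X\cup B)\ge d(X)$, at most as many go from $B$ to $X$. Thus $d(B)\le66r$.

\paragraph{Meeting all long pieces.} Let $h=r/(2100\alpha)$. Call a piece \emph{long} if it lies in $B$ and $\pi$ varies by more than $h$ on it. Let $q=2^b$ be the least power of two with $qh\ge66r(2b+1)$, so that $q=O(\alpha\log(2\alpha))$. We claim that for every $Z_0\subseteq W$ and all long pieces $P_1,\dots,P_q$, some $P_i$ meets $\cl(Z_0\cup\bigcup_{j\ne i}P_j)$.

Suppose not. Index the pieces by $b$-bit strings, and let $Y_\beta$ be the closure of $Z_0$ together with the pieces whose $\beta$th bit is $1$. It contains those pieces and, by monotonicity, avoids the others. Since $d(Y_\beta)\le d(Y_\beta\cup B)$, at most $d(B)$ edges of $\delta(Y_\beta)$ lie inside $B$. The sets $Y_1,\dots,Y_b$ partition $B$ into cells $D_i\supseteq P_i$. By~\eqref{eq:lip},
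\[
qh<\sum_id(D_i)\le(2b+1)\,d(B)\le66r(2b+1),
\]
a contradiction.

Now draw $q$ pieces independently and uniformly from the long pieces that avoid the current closure. By the claim and symmetry, with probability at least $1/q$ the last one meets the closure of $Z$ together with the first $q-1$. So adding some $q-1$ pieces to $Z$ makes the closure meet at least a $1/q$ fraction of the remaining long pieces. After $O(q\log m)$ repetitions, the new closure $X'\supseteq X$ meets every long piece. We have added $O(q^2\log m)=O(\log^4m)$ pieces.

\paragraph{Halving $r$.} Let $B^*=B\setminus X'$. At most $33r$ edges go from $B^*$ to $V\setminus(X'\cup B^*)$, so $d(B^*)\le66r$ as before. The function $\pi$ varies by at most $h$ on every piece in $B^*$, so Lemma~\ref{lem:thin} applies to $B^*$.

Each of the intervals $(c-r,\,c-r/2-h)$ and $(c+r/2+h,\,c+r)$ contains $300\alpha$ disjoint half-open intervals of length $3h$. In each case, one of these accounts for at most $66r/(300\alpha)$ edges of $\delta(B^*)$. Lemma~\ref{lem:thin} therefore gives sets $T_1,T_2\subseteq B^*$, each with at most $r/4$ edges to the rest of $B^*$, such that within $B^*$
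\[
\{\pi\le c-r\}\subseteq T_1\subseteq\{\pi<c-r/2-h\},\qquad\{\pi\le c+r/2+h\}\subseteq T_2\subseteq\{\pi<c+r\}.
\]
We check the invariant for $B'=T_2\setminus T_1$, $X'$ and $r/2$. Condition (i) is immediate. By the old condition (iii), every edge of $G[W\setminus X']$ with an end in $B'$ lies inside $B^*$, which gives (ii). Finally, an edge of $G[W\setminus X']$ whose interval meets $[c-r/2,c+r/2]$ also lies inside $B^*$. The values of $\pi$ at its ends then differ by at most $h$, so both ends are in $B'$. This gives (iii) and completes the proof. \qed

\end{document}
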